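\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Resonant averaging and periodic oscillations\\ in finite-range interacting particle systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Markov dynamics of spins with finitely many values on $\Z^d$, with a generator
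$$
\cL f(v)=\sum_{x\in\Z^d}\sum_{w\ne v_x}c_x(v,w)\big(f(v^{x,w})-f(v)\big)
$$
whose rates are translation invariant, strictly positive and of finite range. It is an old question whether the law of such a system can oscillate periodically in time. We prove that it can, in every dimension $d\ge3$. For any frequencies $\lambda_1,\dots,\lambda_n$ we construct a system in which, for every translation invariant initial law, the large-scale average $M\in\C^n$ of the spins eventually follows the equation
$$
\dot M_k=i\lambda_kM_k,\qquad |M|\ge1 .
$$
For $d\ge4$ we obtain periodic orbits with two spin values. We also construct probabilistic cellular automata with positive rates and quasi-periodic orbits. The proofs use averaging over a finite group of rotations, which gives a finite-spin model an exact continuous symmetry.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Particle systems}
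Let $S$ be a finite set. For $v\in S^{\Z^d}$, $x\in\Z^d$ and $w\in S$, let $v^{x,w}$ be the configuration $v$ with $v_x$ replaced by $w$. Consider the Markov process with the generator
\begin{equation}\label{gen}
\cL f(v)=\sum_{x\in\Z^d}\sum_{w\ne v_x}c_x(v,w)\big(f(v^{x,w})-f(v)\big).
\end{equation}
We call it a {\it regular system} if the rates $c_x(v,w)$ are translation invariant, are strictly positive, and depend only on the spins $v_y$ with $|y-x|_\infty\le r_0$. The number $r_0<\infty$ is the {\it range}. A regular system defines a Feller semigroup $P_t$, see \cite{Lig}. We write $\mu P_t$ for the law at time $t$ of the process with initial law $\mu$.

In a finite box a regular system is an irreducible Markov chain, so its law converges. This work concerns the infinite lattice and the following question.
\medskip

\noindent{\it Does some regular system have a periodic orbit, that is, a non-stationary measure $\mu$ such that $\mu P_T=\mu$ for some $T>0$?}
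\medskip

The spins are updated by independent Poisson clocks. A periodic orbit thus means that local noisy interactions keep time for ever with a bounded error.

\subsection{Collective oscillations}
In physics this phenomenon is called spontaneous breaking of the time-translation symmetry. Grinstein, Mukamel, Seidin and Bennett \cite{GMSB} compared the local phase of the oscillation with the height of a growing interface. They predicted that short-range noisy systems can oscillate if $d>2$, and generically cannot if $d\le2$. Synchronised oscillations are seen in simulations of three-state systems in dimensions three and higher \cite{WVKL}. For cellular automata, quasi-periodic collective motion was found numerically by Chat\'e and Manneville \cite{CM}. A mathematical discussion of the subject may be found in \cite{Sw,KJ}.

\subsection{Rigorous results on periodic behaviour}
The question is related to the problem in \cite[Chapter I]{Lig}, whether a particle system with a unique stationary measure has to converge to it. For $d=1$, Mountford \cite{Mou} and Ram\'irez and Varadhan \cite{RV} proved that every limit point of $\mu P_t$ is stationary. So in that dimension there are no periodic orbits.

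Periodic orbits are known to exist when one of our requirements is dropped. They occur in mean-field models, e.g.\ see \cite{Sch}. Maes and Shlosman \cite{MS} obtained them for {\it continuous} spins, by adding a uniform rotation to the stochastic XY model on $\Z^3$. They conjectured that a driven clock model, which has finitely many spin values, rotates as well.

The work closest to ours is that of Jahnel and K\"ulske \cite{JK14}. They discretise the XY model as in \cite{EKO} and construct, for $d\ge3$, a finite-spin system with a periodic orbit. Their rates are obtained by integrating out the continuous spins conditionally on the discrete ones, and have {\it infinite range}. The same holds for their discrete-time process \cite{JK15} and for the long-range examples of K\"oppl and Jahnel in dimensions one and two \cite{KJ}. Truncating the rates destroys the exact identities on which these proofs rest. We know of no earlier example of finite range, in any dimension.

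\subsection{Resonant averaging and hidden rotations}
For $\theta\in\T^n=\R^n/2\pi\Z^n$ let $\Psi_\theta$ be the rotation of $\C^n$ which multiplies the $k$-th coordinate by $e^{i\theta_k}$. Kuksin and Maiocchi \cite{KM} study a fast linear flow of such rotations, perturbed by a polynomial Hamiltonian, damping and noise. They describe it by an effective equation, whose Hamiltonian is the average of the original one along the flow. Since the degree is bounded, this average is determined by the resonances of bounded order. Hence it is invariant under every rotation which respects those resonances, and such rotations may form a larger group than the one over which the average was taken. This group acts on the stationary measures, a fact used in \cite{KM} when the stationary measure is unique.

A similar enlargement of symmetry occurs here for a {\it finite} group of rotations, in a situation where the equilibrium is {\it not} unique. Our spins take values in a finite set $S\subset\C^n$, with angles in $\frac{2\pi}q\Z$. They interact through the Boltzmann weight
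\begin{equation}\label{W0}
\prod_Q\Big(\eps+\Big|\sum_{x\in Q}v_x\Big|^2\Big)^m ,
\end{equation}
where $Q$ runs over the unit cubes of $\Z^d$. The weight has bounded degree in each spin, and for large $q$ the finite group has no non-trivial resonances of that order. As a result, all the rotations $\Psi_\theta$ act on the Gibbs measures, although most of them do not preserve $S$.

Two further observations complete the construction. First, this action is generated by an operator of the form \eqref{gen} with rates of both signs. Adding a large multiple of the heat-bath generator makes the rates positive and does not affect the motion of the Gibbs measures. Second, the form of \eqref{W0} allows an infrared bound, so the hidden symmetry is broken if $d\ge3$. Here we adapt the transfer-operator argument of Fr\"ohlich, Simon and Spencer \cite{FSS}. Infrared bounds for other models with polynomial weights were obtained in \cite{SS}.

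\subsection{Results}
We call a measure {\it homogeneous} if it is invariant under the translations of $\Z^d$, and {\it ergodic} if it is homogeneous and ergodic for these translations. For $S\subset\C^n$ we set
$$
M_R(v)=R^{-d}\sum_{x\in B_R}v_x,\qquad B_R=\{1,\dots,R\}^d .
$$

\noindent{\bf Theorem 1.} Let $d\ge3$, $n\ge1$ and $\Lambda=(\lambda_1,\dots,\lambda_n)\in\R^n$. There exist a finite set $S\subset\C^n$ and a regular system of range one on $S^{\Z^d}$ with the following properties.

i) There are ergodic measures $\mu_\theta$, $\theta\in\T^n$, and a vector $a\in\C^n$ with non-zero components such that
$$
\mu_\theta P_t=\mu_{\theta+t\Lambda},\qquad \mu_\theta(v_0)=\Psi_\theta a\qquad\forall\,\theta\in\T^n,\ t\ge0 .
$$

ii) Let $v(t)$ be the process with any homogeneous initial law. Then for all $s\ge0$ and $R\ge1$
\begin{align*}
&\limsup_{t\to\infty}\E\big|M_R(v(t+s))-\Psi_{s\Lambda}M_R(v(t))\big|^2\le4e(R),\\
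&\limsup_{t\to\infty}\E\big(1-|M_R(v(t))|\big)_+^2\le e(R).
\end{align*}
Here $e(R)\to0$ as $R\to\infty$, and the function $e$ depends only on $d$ and $n$.
\medskip

For $n=1$ and $\Lambda=1$, assertion i) gives a periodic orbit of minimal period $2\pi$ and answers the question above. For rationally independent frequencies the orbit is dense in an $n$-torus of measures. Assertion ii) shows that the oscillations need no preparation of the initial state. They also appear if, say, the spins are initially independent.

With one more dimension the result holds for spin-flip systems.
\medskip

\noindent{\bf Theorem 2.} For every $d\ge4$ there is a regular system on $\{0,1\}^{\Z^d}$ which has a periodic orbit formed by homogeneous measures.
\medskip

A {\it probabilistic cellular automaton} updates all spins simultaneously and independently, by a translation invariant rule of finite range. It has {\it positive rates} if every spin value always has positive probability.
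\medskip

\noindent{\bf Theorem 3.} Let $d\ge3$. For every sufficiently small $\alpha>0$ there is a probabilistic cellular automaton $K$ on $\Z^d$, with a finite alphabet, range one and positive rates, and a weakly continuous family of distinct homogeneous measures $\nu_\theta$, $\theta\in\T^1$, such that $\nu_\theta K=\nu_{\theta+\alpha}$.
\medskip

If $\alpha/2\pi$ is irrational, these orbits are quasi-periodic.

Our rates are specially chosen. We do not prove that the oscillations survive arbitrary small perturbations of the rates, and we do not treat the particular clock model of \cite{MS}. We describe all homogeneous stationary measures (Corollary~\ref{c.stat}) but, unlike \cite{JK14}, do not prove that there is only one. The case $d=2$, and the case of two spin values for $d=3$, are not covered.

Theorem 1 is derived in Section~\ref{s3}, and Theorems 2 and 3 in Section~\ref{s4}. The statements on symmetry breaking used there are proved in Section~\ref{s5}.
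\medskip

\noindent{\bf Notation and Agreement.} A function is {\it local} if it depends on finitely many spins, and $\mu(f)=\int f\,d\mu$. We identify $\C^n$ with $\R^{2n}$ and write $u\cdot u'$ for the real scalar product. {\it Polynomials} on $\C^n$ are polynomials in the real coordinates, and $\gamma$ is the standard Gaussian measure on $\R^{2n}$. By $dk$ we denote the normalised Lebesgue measure on $\T^d=[-\pi,\pi)^d$. Constants $C$ do not depend on the size of a box or on boundary conditions.

\section{Preliminaries}

\subsection{Gibbs measures and the forward equation}\label{s2.1}
A {\it weight} $W$ is a formal product of all translates of finitely many positive local functions on $S^{\Z^d}$. A measure is {\it Gibbs} if its conditional law in each finite set, given the other spins, is proportional to $W$. For one site this law is
$$
p_x(w|v)=W(v^{x,w})\Big/\sum_{w'\in S}W(v^{x,w'}).
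$$
It is a local function of $v$, bounded below by some $p_*>0$. Let $\cG$ be the set of Gibbs measures and $\cG_h$ the set of homogeneous ones. We use the following standard facts, see \cite[Chapters 1, 4, 7, 14]{Geo}.

(G1) A measure whose one-site conditional laws are $p_x$ is Gibbs. The set $\cG$ is convex and compact. Limit points of the Gibbs distributions on growing discrete tori belong to $\cG_h$.

(G2) The extreme points of $\cG_h$ are the ergodic Gibbs measures, and every element of $\cG_h$ is a mixture of them.

(G3) Almost all conditional laws of a Gibbs measure, given the tail $\sigma$-algebra, are Gibbs.

The {\it heat-bath generator} $\cL^0$ is the operator \eqref{gen} with the rates $p_x(w|v)$. By the definition of $\cG$,
\begin{equation}\label{hb}
\mu(\cL^0f)=0\qquad\text{for all $\mu\in\cG$ and all local $f$.}
\end{equation}

\begin{lemma}\label{l.forw}
Consider a regular system and probability measures $\mu_t$, $t\ge0$. Assume that $\frac d{dt}\mu_t(f)=\mu_t(\cL f)$ for every local $f$. Then $\mu_t=\mu_0P_t$.
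\end{lemma}
\begin{proof}
The curve $\mu_t$ is weakly continuous. Local functions form a core of $\cL$, see \cite[Section I.3]{Lig}. So the identity $\mu_t(f)=\mu_0(f)+\int_0^t\mu_s(\cL f)\,ds$ extends to the domain of $\cL$. For $f$ in this domain the function $s\mapsto\mu_s(P_{t-s}f)$ then has zero derivative on $[0,t]$.
\end{proof}

\subsection{Resonant averaging over a finite group}\label{s2.2}
Fix integers $n,m\ge1$ and set
$$
\kappa=2^{d+1}m,\qquad q=2\kappa+1 .
$$
Write $u\in\C^n$ in the action-angle variables, $u_k=\sqrt{2I_k}\,e^{i\varphi_k}$. Under $\gamma$ these variables are independent, the angles are uniform, and the actions have the law $e^{-I}dI$. The Gauss--Laguerre quadrature with $\kappa$ nodes is a probability measure on $\kappa$ positive points which has the same moments as $e^{-I}dI$ up to the order $2\kappa-1$. Let $\rho$ be the law of $u$ when the variables are still independent, the actions have this discrete law, and the angles are uniform on the multiples of $2\pi/q$. Our set of spin values is
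$$
S=\operatorname{supp}\rho,\qquad |S|=(\kappa q)^n .
$$

\begin{lemma}\label{l.aver}
If $p$ is a polynomial on $\C^n$ of degree at most $2\kappa$, then $\rho(p)=\gamma(p)$.
\end{lemma}
\begin{proof}
Let $p=u^l\bar u^{l'}$, where $l,l'$ are multi-indices and $|l|+|l'|\le2\kappa$. Its average over the discrete angles vanishes unless the resonance relation $l-l'\in q\Z^n$ holds. As $q>2\kappa$, this relation means that $l=l'$. So the discrete and the continuous averaging keep the same monomials. These are $(2I)^l$ with $|l|\le\kappa$, and the quadrature is exact for them.
\end{proof}

\subsection{Rotations of functions on $S$}
Let $\cP$ be the space of real polynomials of degree at most $\kappa$. By Lemma~\ref{l.aver}, restriction to $S$ is an isometry from $\cP\subset L_2(\gamma)$ into $L_2(\rho)$. So we may regard $\cP$ as a subspace of $L_2(\rho)=\R^S$. Let $\Pi$ be the orthogonal projection onto it. For a unitary matrix $g\in U(n)$ define
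$$
r_gf=(f-\Pi f)+(\Pi f)\circ g,\qquad f\in\R^S .
$$
The operator $r_g$ depends smoothly on $g$, and $r_{\rm id}={\rm id}$, $r_gr_{g'}=r_{g'g}$, $r_g1=1$. It need not preserve positivity. Since $\gamma$ is $g$-invariant, for $p\in\cP$ we have
\begin{equation}\label{dual}
\rho(p\,r_gf)=\gamma\big(p\;(\Pi f)\circ g\big)=\gamma\big((p\circ g^{-1})\,\Pi f\big)=\rho\big((p\circ g^{-1})f\big).
\end{equation}
For a local function $f$ on $S^{\Z^d}$, let $R_gf$ be the result of applying $r_g$ in every variable. It is well defined since $r_g1=1$, and it depends on the same spins as $f$.

\section{Rotating states}\label{s3}

\subsection{The weight and its symmetries}
Non-negative polynomials $p\in\cP$ with $\gamma(p)=1$ form a bounded subset of the finite-dimensional space $\cP$. So the Lebesgue densities of the measures $p\,d\gamma$ are uniformly bounded. Since $\eps/(\eps+|u|^2)\le\sqrt\eps$ for $|u|^2\ge\sqrt\eps$, we can fix $\eps>0$ so small that
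\begin{equation}\label{eps}
\int\frac{|u+u'|^2}{\eps+|u+u'|^2}\,p(u)\,\gamma(du)\ge\frac12\qquad\text{for all such $p$ and all $u'\in\C^n$.}
\end{equation}
A {\it cube} is a set $Q=x+\{0,1\}^d$, and we write $v(Q)=\sum_{y\in Q}v_y$. Consider the weight
\begin{equation}\label{W}
W(v)=\prod_x\rho(v_x)\prod_Q\Phi(v(Q)),\qquad \Phi(u)=(\eps+|u|^2)^m .
\end{equation}

For a finite set $B$ and $\xi\in(\C^n)^{B^c}$, let $W_B(v|\xi)$ be the product of the factors $\Phi$ over the cubes which meet $B$, with the spins $v$ in $B$ and $\xi$ outside $B$. Note that $\xi$ is not required to take values in $S$. Each site belongs to $2^d$ cubes, so
\begin{equation}\label{WB}
W_B(\cdot|\xi)\in\cP^{\otimes B},\qquad W_B(g^{-1}v|\xi)=W_B(v|g\xi).
\end{equation}
Let $\mu_B^\xi$ be the probability measure on $S^B$ proportional to $W_B(\cdot|\xi)\,\rho^{\otimes B}$.

\begin{lemma}\label{l.symm}
For $\mu\in\cG$ and $g\in U(n)$ the functional $f\mapsto\mu(R_gf)$ defines a Gibbs measure $g\circ\mu$. This is an action of $U(n)$ on $\cG$. It preserves homogeneity and ergodicity, and
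\begin{equation}\label{mean}
(g\circ\mu)(v_0)=g\,\mu(v_0).
\end{equation}
\end{lemma}
\begin{proof}
Let $f$ depend on the spins in $B$. Applying \eqref{dual} in each variable and using \eqref{WB}, we get
\begin{equation}\label{key}
\rho^{\otimes B}\big(W_B(\cdot|\xi)\,R_gf\big)=\rho^{\otimes B}\big(W_B(\cdot|g\xi)\,f\big).
\end{equation}
The case $f=1$ shows that the normalising constants for $\xi$ and $g\xi$ coincide. Hence
$$
\mu(R_gf)=\int\mu_B^{\xi}(R_gf)\,\mu(d\xi)=\int\mu_B^{g\xi}(f)\,\mu(d\xi).
$$
So the functional is positive and defines a probability measure. If all cubes containing $x$ lie in $B$, then under every $\mu_B^{g\xi}$ the conditional law of $v_x$ is $p_x$. The same is then true for the marginal of $g\circ\mu$ in $B$. As $B$ is arbitrary, $g\circ\mu\in\cG$ by (G1).

Since $R_gR_{g'}=R_{g'g}$, we have an action. It is affine and commutes with translations, so it preserves $\cG_h$ and its extreme points. Finally, \eqref{mean} holds because linear functions belong to $\cP$.
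\end{proof}

In the rest of this section $d\ge3$ and $m=4n+1$. Then the symmetry is broken in every ergodic state:

\begin{proposition}\label{p.order}
Every ergodic Gibbs measure $\mu$ for the weight \eqref{W} satisfies
$$
|\mu(v_0)|\ge1,\qquad \mu\big(|M_R-\mu(v_0)|^2\big)\le e(R),
$$
where $e(R)\to0$ as $R\to\infty$ and $e$ depends only on $d$ and $n$.
\end{proposition}
The proof is given in Section~\ref{s5.2}.

\subsection{The particle system}
Denote
$$
D=\frac d{dt}\,r_{\Psi_{t\Lambda}}\Big|_{t=0}.
$$
If $\{\phi_j\}$ is an orthonormal basis of $\cP$, for instance the Hermite basis, then the matrix of this operator is
$$
D(u,w)=\rho(w)\sum_j\phi_j(w)\sum_{k=1}^n\lambda_k\frac{\partial\phi_j}{\partial\varphi_k}(u),\qquad u,w\in S.
$$
Since $D1=0$, we have $Df(u)=\sum_{w\ne u}D(u,w)(f(w)-f(u))$. Let $\cD=\sum_xD_x$, where $D_x$ is $D$ acting in the variable $v_x$. Choose $C_0>p_*^{-1}\max|D(u,w)|$ and define
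\begin{equation}\label{rates}
c_x(v,w)=D(v_x,w)+C_0\,p_x(w|v),\qquad w\ne v_x .
\end{equation}
These are the rates of a regular system of range one, with the generator $\cL=\cD+C_0\cL^0$.

\begin{theorem}\label{t.rot}
For the system \eqref{rates}, $\ \mu P_t=\Psi_{t\Lambda}\circ\mu$ for all $\mu\in\cG$ and $t\ge0$.
\end{theorem}
\begin{proof}
Set $\mu_t=\Psi_{t\Lambda}\circ\mu$ and let $f$ be local. By Lemma~\ref{l.symm}, $\mu_t\in\cG$ and $\mu_{t+s}(f)=\mu_t(R_{\Psi_{s\Lambda}}f)$. Differentiating at $s=0$ and using \eqref{hb}, we find that
$$
\frac d{dt}\mu_t(f)=\mu_t(\cD f)=\mu_t(\cL f).
$$
It remains to apply Lemma~\ref{l.forw}.
\end{proof}

\subsection{Stationary measures and the initial-value problem}
For $\mu\in\cG$ and a local $f$, the function $\theta\mapsto(\Psi_\theta\circ\mu)(f)$ is a trigonometric polynomial $\sum_lf_le^{il\cdot\theta}$. So by Theorem~\ref{t.rot} the time averages of $\mu P_t$ converge to the {\it resonant average} $\lan\mu\ran_\Lambda$, given by
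$$
\lan\mu\ran_\Lambda(f)=\sum_{l\cdot\Lambda=0}f_l .
$$
This is a stationary Gibbs measure, and it is homogeneous if $\mu$ is. With such a measure at hand, the relative entropy method gives the following result.

\begin{proposition}\label{p.attr}
If $\nu$ is homogeneous, then every limit point of $\nu P_t$ as $t\to\infty$ belongs to $\cG_h$.
\end{proposition}
The method is due to Holley \cite{Hol}, and was extended to non-reversible systems in \cite{Ku,JKo}. We include the short proof for our case in the Appendix.

\begin{corollary}\label{c.stat}
The homogeneous stationary measures of the system \eqref{rates} are exactly the measures $\lan\mu\ran_\Lambda$, $\mu\in\cG_h$. If all $\lambda_k$ are non-zero, then none of them is ergodic.
\end{corollary}
\begin{proof}
A homogeneous stationary measure $\mu$ is Gibbs by Proposition~\ref{p.attr}, so it equals its resonant average. By \eqref{mean} the vector $\mu(v_0)$ is fixed by all $\Psi_{t\Lambda}$. If all $\lambda_k\ne0$, it vanishes, and Proposition~\ref{p.order} shows that $\mu$ is not ergodic.
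\end{proof}

\noindent{\it Proof of Theorem 1.} i) Take an ergodic $\mu\in\cG$. By Proposition~\ref{p.order}, $a=\mu(v_0)\ne0$. Replacing $\mu$ by a suitable $g\circ\mu$, we make all components of $a$ non-zero. By Lemma~\ref{l.symm} and Theorem~\ref{t.rot}, the measures $\mu_\theta=\Psi_\theta\circ\mu$ are as required.

ii) Let $\E_v$ refer to the process started at $v$. By the Feller property the functions
$$
F_1(v)=\E_v\big|M_R(v(s))-\Psi_{s\Lambda}M_R(v)\big|^2,\qquad F_2(v)=\big(1-|M_R(v)|\big)_+^2
$$
are continuous. Start the process from an ergodic $\mu\in\cG$, and let $a=\mu(v_0)$. Then the law of $v(s)$ is an ergodic Gibbs measure with the mean $\Psi_{s\Lambda}a$. By Proposition~\ref{p.order}, both $M_R(v(s))$ and $\Psi_{s\Lambda}M_R(v(0))$ are within $L_2$-distance $e(R)^{1/2}$ from $\Psi_{s\Lambda}a$, and $|a|\ge1$. Therefore
$$
\mu(F_1)\le4e(R),\qquad\mu(F_2)\le e(R).
$$
By (G2) these inequalities hold for all $\mu\in\cG_h$. If $\nu$ is the initial law in ii), the two expectations there equal $(\nu P_t)(F_1)$ and $(\nu P_t)(F_2)$. So the assertion follows from compactness and Proposition~\ref{p.attr}. \qed

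\section{Spin-flip systems and cellular automata}\label{s4}
In this section $n=1$ and $\Lambda=1$. We write $r_\theta$ for $r_{\Psi_\theta}$.

\subsection{Two spin values}\label{s4.1}
Let $d\ge4$. We keep the objects $S,\rho,\Phi$, with an integer $m$ to be chosen later. We call the last coordinate direction vertical and the other directions horizontal.

Let $j_0=\lceil\log_2|S|\rceil$ and $\ell=2j_0+3$. Encode the elements of $S$ by distinct binary {\it words} of length $\ell$ of the form
$$
1\,1\,0\,b_1\,0\,b_2\,0\dots b_{j_0}\,0 .
$$
A word contains $11$ only at its beginning, and it ends with $0$. So two words in a binary sequence cannot overlap. In particular, replacing one word by another in the same place neither creates nor destroys any other word.

For $\sigma\in\{0,1\}^{\Z^d}$ read $\ell$ spins upwards, starting at $x$. If they form a word, we call $x$ {\it occupied} and denote by $v_x=v_x(\sigma)\in S$ the value of that word. Otherwise we set $v_x=0$. The {\it skeleton} of $\sigma$ consists of the set of occupied sites and the spins outside the words. For a given skeleton the values of the words are arbitrary.

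A horizontal cube $Q=x+\{0,1\}^{d-1}\times\{0\}$ is {\it active} if all its sites are occupied. For $z>1$ consider the following weight on $\{0,1\}^{\Z^d}$:
\begin{equation}\label{W2}
W(\sigma)=\prod_{x\text{ occupied}}\rho(v_x)\prod_{Q\text{ active}}z\,\Phi(v(Q)).
\end{equation}
In this subsection $\cG$ and $\cG_h$ refer to \eqref{W2}.

Let $\theta=(\theta_j,\ j\in\Z)$ be a sequence of angles. For a local $f$ define $R_\theta f$ by applying, for each fixed skeleton, the operator $r_{\theta_{x_d}}$ to the value of the word at every occupied site $x$. The function $R_\theta f$ is local, and $R_\theta R_{\theta'}=R_{\theta+\theta'}$.

\begin{lemma}\label{l.symm2}
If $\mu\in\cG$, then $f\mapsto\mu(R_\theta f)$ defines a measure $\theta\circ\mu\in\cG$, and $(\theta\circ\mu)(v_0)=e^{i\theta_0}\mu(v_0)$.
\end{lemma}
\begin{proof}
Take a large box $B$, and call a word external if it is not contained in $B$. Condition $\mu$ on the spins outside $B$ and on the positions and values of the external words. The conditional law is proportional to $W$ on a finite set $X$ of configurations. This set is a disjoint union, over skeletons, of copies of $S^{B'}$, where $B'$ is the set of positions of the remaining words.

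Let $f$ depend on spins at distance more than $\ell$ from $B^c$. Then $R_\theta$ acts on $f$ only through the variables in $B'$. The sites of a horizontal cube have the same height, so they are rotated by the same angle. Thus the computation \eqref{key} applies for each skeleton. Summing over the skeletons we get
$$
\sum_XW\,R_\theta f=\sum_XW^\theta f,
$$
where $W^\theta>0$ is obtained from $W$ by rotating the external values in the arguments of $\Phi$. Dividing by the same identity for $f=1$, we see that on such functions $\theta\circ\mu$ is a mixture of probability measures proportional to $W^\theta$.

A flip at distance more than $3\ell$ from $B^c$ preserves $X$ and changes $W^\theta$ and $W$ by the same factor. So $\theta\circ\mu\in\cG$ by (G1). The last assertion holds since $R_\theta v_0=e^{i\theta_0}v_0$.
\end{proof}

For $\mu\in\cG_h$ let $M^j$ be the limit of the averages of $v_x$ over large horizontal boxes at height $j$. By the ergodic theorem it exists a.s.\ and in $L_2$.

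\begin{proposition}\label{p.order2}
For suitable $m$ and $z$ there is $\mu\in\cG_h$ such that $\mu(|M^0|)>0$.
\end{proposition}
The proof is given in Section~\ref{s5.3}.
\medskip

\noindent{\it Proof of Theorem 2.}

\noindent{\bf Step 1.} {\it The initial measure.} Take $\mu$ from Proposition~\ref{p.order2}. Set $\theta_j(\sigma)=-\operatorname{Arg}M^j(\sigma)$, where $\operatorname{Arg}0=0$, and define
$$
\mu_0(f)=\int(R_{\theta(\sigma)}f)(\sigma)\,\mu(d\sigma).
$$
The sequence $\theta(\sigma)$ is tail-measurable. So by (G3) and Lemma~\ref{l.symm2}, $\mu_0$ is a mixture of Gibbs measures. The sequence is unchanged by horizontal translations of $\sigma$ and is shifted by the vertical ones. Hence $\mu_0\in\cG_h$ and
$$
\mu_0(v_0)=\mu(e^{i\theta_0}v_0)=\mu(e^{i\theta_0}M^0)=\mu(|M^0|)>0 .
$$
Let $\mu_t\in\cG_h$ be obtained from $\mu_0$ by the rotation with $\theta_j\equiv t$. This curve is $2\pi$-periodic. It is not constant, since $\mu_t(v_0)=e^{it}\mu_0(v_0)$.
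\medskip

\noindent{\bf Step 2.} {\it The rates.} As in Theorem~\ref{t.rot}, $\frac d{dt}\mu_t(f)=\mu_t(\cD f)$, where now $\cD$ is the sum of the operators $D$ acting on the values of the words. Let $\sigma^A$ be $\sigma$ with the spins in $A$ flipped. Then $\cD f$ is the sum of all translates of finitely many expressions
$$
a(\sigma)\big(f(\sigma^A)-f(\sigma)\big),
$$
where $a$ is local and $A=\{y_1,\dots,y_N\}$ is finite. We reduce them to single flips.

For a finite set $A'$ the function $J_{A'}(\sigma)=W(\sigma^{A'})/W(\sigma)$ is local, and every $\mu'\in\cG$ satisfies $\int F(\sigma^{A'})\,d\mu'=\int FJ_{A'}\,d\mu'$. Put $A_j=\{y_1,\dots,y_{j-1}\}$. Telescoping $f(\sigma^A)-f(\sigma)$, we get
$$
\int a(\sigma)\big(f(\sigma^A)-f(\sigma)\big)\,d\mu'
=\sum_{j=1}^N\int a(\sigma^{A_j})J_{A_j}(\sigma)\big(f(\sigma^{\{y_j\}})-f(\sigma)\big)\,d\mu' .
$$
So there is an operator $\cD'$ of the form \eqref{gen}, with translation invariant real rates of finite range, such that $\mu'(\cD f)=\mu'(\cD'f)$ for all $\mu'\in\cG$. For large $C_0$ the operator $\cL=\cD'+C_0\cL^0$ defines a regular system. By \eqref{hb} and Lemma~\ref{l.forw}, $\mu_t=\mu_0P_t$. \qed

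\subsection{Discrete time}
{\it Proof of Theorem 3.} We return to the weight \eqref{W} with $m=5$ and to the measures $\mu_\theta$ of Theorem 1. For $b,u\in S$ let $k(b,u)=\mathbf 1_{b=u}+\delta$. Consider the linear system
$$
\Phi(v(Q))=\sum_{a\in S^Q}\beta(a)\prod_{x\in Q}k(a_x,v_x),\qquad v\in S^Q,
$$
for the unknown function $\beta$. For $\delta=0$ its matrix is the identity and $\beta>0$. So we can fix $\delta>0$ for which it still has a positive solution.

Attach to every cube $Q$ a variable $a_Q\in S^Q$, and define two product kernels:
\begin{align*}
K_1:&\ \text{given $v$, the $a_Q$ are independent, with laws }\ \frac{\beta(a_Q)\prod_{x\in Q}k(a_{Q,x},v_x)}{\Phi(v(Q))};\\
K_2:&\ \text{given $a$, the $v_x$ are independent, with laws }\propto\rho(v_x)\prod_{Q\ni x}k(a_{Q,x},v_x).
\end{align*}
Let $\mu\in\cG$ and let $(v,a)$ have the law $\mu(dv)K_1(v,da)$. Consider the conditional law of finitely many $v_x$, given all the other variables. The factors $\Phi$ in it cancel, and what remains is the product law prescribed by $K_2$. Hence $K_2$ is the conditional law of $v$ given $a$, and $\mu K_1K_2=\mu$.

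Now multiply each one-site law of $K_2$, regarded as a row vector, by the matrix $r_{2\alpha}$. The entries still sum to one, since $r_{2\alpha}1=1$. There are finitely many such vectors and they are strictly positive, so they remain so for small $\alpha$. We get a product kernel $K_2'$ such that $K_2'f=K_2R_{\Psi_{2\alpha}}f$. Therefore
$$
\mu_\theta K_1K_2'=\mu_{\theta+2\alpha}.
$$
Store $a_Q$ at the site $x$, where $Q=x+\{0,1\}^d$. Let the automaton $K$ map $(v,a)$ to $(v',a')$, where $v'$ and $a'$ are independent and have the laws $K_2'(a,\cdot)$ and $K_1(v,\cdot)$. It has range one and positive rates. The measures $\nu_\theta=\mu_\theta\otimes(\mu_{\theta-\alpha}K_1)$ are homogeneous, distinct and continuous in $\theta$, and
$$
\nu_\theta K=(\mu_{\theta-\alpha}K_1K_2')\otimes(\mu_\theta K_1)=\nu_{\theta+\alpha}.
$$
This proves the theorem. \qed

\section{Proof of Propositions \ref{p.order} and \ref{p.order2}}\label{s5}
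By Lemma~\ref{l.aver}, second moments in a finite volume do not change if we replace $\rho$ by $\gamma$. After this replacement the spins are continuous, so we may shift them and integrate by parts. Continuous spins will be denoted by $h$.

\subsection{Gaussian domination}
\begin{lemma}\label{l.GD}
Let $L\ge4$ be even and let $\mathcal A$ be a finite set. Let $F(u;a,a')>0$, where $u\in\R^N$ and $a,a'\in\mathcal A$, be a polynomial in $u$, symmetric in $a,a'$. Assume that the variables $(h^j,a^j)$, $j\in\Z/L\Z$, have a density proportional to
$$
\prod_je^{-|h^j|^2/2}F(h^j+h^{j+1};a^j,a^{j+1}).
$$
Then for any vectors $f^j\in\R^N$
$$
\E\exp\Big(\sum_jf^j\cdot(h^{j+1}-h^j)\Big)\le\exp\Big(2\sum_j|f^j|^2\Big).
$$
\end{lemma}
\begin{proof}
The kernel
$$
T(h,a;h',a')=e^{-|h|^2/4}F(h+h';a,a')\,e^{-|h'|^2/4}
$$
defines a selfadjoint Hilbert--Schmidt operator in $L_2(\R^N\times\mathcal A)$. As $L$ is even, the normalising constant is $Z=\operatorname{tr}T^L=\|T\|_L^L$, where $\|\cdot\|_L$ is the Schatten norm. Set
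$$
g^j=f^j+f^{j-1},\qquad u^j=f^j-f^{j-1},
$$
and let $T_j$ have the kernel $T(h+g^j,a;h'-g^{j+1},a')$. Shifts are unitary, so $\|T_j\|_L=\|T\|_L$. By H\"older's inequality $Z\ge\operatorname{tr}(T_0\cdots T_{L-1})$. That is,
$$
Z\ge\sum_{(a^j)}\int\prod_je^{-(|h^j|^2+|g^j|^2)/2}F(h^j+h^{j+1}+g^j-g^{j+1};a^j,a^{j+1})\,dh .
$$
Since $u^j+u^{j+1}=g^{j+1}-g^j$, the substitution $h^j\to h^j+u^j$ removes the shifts from the arguments of $F$. It gives
$$
1\ge\exp\Big(-\frac12\sum_j\big(|g^j|^2+|u^j|^2\big)\Big)\,\E\exp\Big(-\sum_ju^j\cdot h^j\Big).
$$
Here $\sum(|g^j|^2+|u^j|^2)=4\sum|f^j|^2$ and $-\sum u^j\cdot h^j=\sum f^j\cdot(h^{j+1}-h^j)$.
\end{proof}

\subsection{Proof of Proposition \ref{p.order}}\label{s5.2}
Let $\mu$ be an ergodic Gibbs measure. Take $B=B_L$ with a large even $L$, and let $\partial B$ be its inner boundary. We write $\nabla_ih_x=h_{x+e_i}-h_x$.
\medskip

\noindent{\bf Step 1.} {\it Continuous spins.} For $\xi\in S^{B^c}$ let $\hat\mu^\xi$ be the probability measure on $(\C^n)^B$ proportional to $W_B(\cdot|\xi)\,\gamma^{\otimes B}$. Identifying $B$ with the torus $(\Z/L\Z)^d$, let $\hat\mu$ be the probability measure proportional to $\prod_Q\Phi(h(Q))\,\gamma^{\otimes B}$, where $Q$ runs over the cubes of the torus. Since $\kappa+2\le2\kappa$, Lemma~\ref{l.aver} gives
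\begin{equation}\label{same}
\mu(p)=\int\hat\mu^\xi(p)\,\mu(d\xi)
\end{equation}
for every polynomial $p$ of degree at most two in the spins in $B$. For the same reason $\hat\mu^\xi(|h_x|^2)$ and $\hat\mu(|h_x|^2)$ do not exceed $\max_{u\in S}|u|^2$.

Cut the torus into layers $h^j=(h_x,\ x_i=j)$. The product of the factors $\Phi$ between two consecutive layers is a polynomial in $h^j+h^{j+1}$. So by Lemma~\ref{l.GD}, for each $i\le d$,
\begin{equation}\label{GD}
\hat\mu\Big(\exp\sum_xf_x\cdot\nabla_ih_x\Big)\le\exp\Big(2\sum_x|f_x|^2\Big).
\end{equation}

\noindent{\bf Step 2.} {\it Removing the periodic boundary conditions.} The two weights differ only in the boundary cubes, and $|\log\Phi(u)|\le C(1+|u|^2)$. Hence $\log(d\hat\mu^\xi/d\hat\mu)=Y+\text{const}$, where $|Y|\le C\sum_{x\in\partial B}(1+|h_x|^2)$. So the relative entropy satisfies
\begin{equation}\label{ent}
H(\hat\mu^\xi|\hat\mu)\le H(\hat\mu^\xi|\hat\mu)+H(\hat\mu|\hat\mu^\xi)=\hat\mu^\xi(Y)-\hat\mu(Y)\le CL^{d-1}.
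\end{equation}
Fix $i$, a unit vector $u\in\R^{2n}$ and a finitely supported real sequence $(b_y)$. Denote $|b|^2=\sum b_y^2$ and $\hat b(k)=\sum b_ye^{ik\cdot y}$, and set
$$
X_x=\sum_yb_y\,u\cdot\nabla_ih_{x+y},\qquad x\in B,
$$
with indices taken modulo $L$. Let $\zeta$ be a standard Gaussian vector in $\R^B$. For small $t>0$, inequality \eqref{GD} gives
\begin{align*}
\hat\mu\big(e^{t|X|^2/2}\big)&=\E_\zeta\,\hat\mu\big(e^{\sqrt t\,\zeta\cdot X}\big)\le\E_\zeta\,e^{2t|b*\zeta|^2}\\
&=\prod_k\big(1-4t|\hat b(k)|^2\big)^{-1/2}\le\exp\big(L^d(2t|b|^2+C_bt^2)\big),
\end{align*}
where $k$ runs over the dual torus. By the entropy inequality and \eqref{ent},
$$
\frac t2\,\hat\mu^\xi(|X|^2)\le H(\hat\mu^\xi|\hat\mu)+\log\hat\mu\big(e^{t|X|^2/2}\big)\le CL^{d-1}+L^d(2t|b|^2+C_bt^2).
$$
In $|X|^2=\sum X_x^2$ we keep the terms in which no index wraps around the torus; there are $L^d(1-o(1))$ of them. We integrate in $\xi$, using \eqref{same} and the homogeneity of $\mu$. Letting first $L\to\infty$ and then $t\to0$, we obtain
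\begin{equation}\label{IR0}
\mu\Big(\Big|\sum_yb_y\,u\cdot\nabla_iv_y\Big|^2\Big)\le4\sum_y|b_y|^2 .
\end{equation}
Separating the real and imaginary parts, we extend this to complex $b$.
\medskip

\noindent{\bf Step 3.} {\it The infrared bound.} Let $\Gamma$ be the positive measure on $\T^d$ such that $\mu(v_x\cdot v_0)=\int e^{ik\cdot x}\Gamma(dk)$. Summing \eqref{IR0} over an orthonormal basis of $\R^{2n}$, we get
$$
\int|\hat b(k)|^2\sin^2(k_i/2)\,\Gamma(dk)\le2n\int|\hat b(k)|^2dk .
$$
Every non-negative continuous function is a uniform limit of functions $|\hat b|^2$. So $\sin^2(k_i/2)\,\Gamma(dk)\le2n\,dk$ for each $i$. Since $|\sin(k_i/2)|\ge|k_i|/\pi$, it follows that
\begin{equation}\label{IR}
\Gamma(dk)\le2n\,\frac{\pi^2}{|k|_\infty^2}\,dk\quad\text{on }\T^d\setminus\{0\},\qquad
\int\frac{\pi^2}{|k|_\infty^2}\,dk=\frac d{d-2}\le3 .
\end{equation}
By ergodicity $\Gamma(\{0\})=|\mu(v_0)|^2$. Thus
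\begin{equation}\label{low}
|\mu(v_0)|^2\ge\mu(|v_0|^2)-6n,
\end{equation}
and
$$
\mu\big(|M_R-\mu(v_0)|^2\big)\le e(R):=2n\int\Big|R^{-d}\sum_{x\in B_R}e^{ik\cdot x}\Big|^2\frac{\pi^2}{|k|_\infty^2}\,dk .
$$
By dominated convergence $e(R)\to0$.
\medskip

\noindent{\bf Step 4.} {\it The size of one spin.} Gaussian integration by parts gives
$$
\sum_{x\in B}\hat\mu^\xi(|h_x|^2)=2nL^d+\sum_{Q\cap B\ne\emptyset}\hat\mu^\xi\Big(\sum_{x\in Q\cap B}h_x\cdot(\nabla\log\Phi)(h(Q))\Big),
$$
where $h=\xi$ outside $B$. As $\nabla\log\Phi$ is bounded, the cubes not contained in $B$ contribute $O(L^{d-1})$. For $Q\subset B$ the corresponding term is
\begin{equation}\label{vir}
2m\,\hat\mu^\xi\Big(\frac{|h(Q)|^2}{\eps+|h(Q)|^2}\Big)\ge m .
\end{equation}
Indeed, the conditional law of one spin in $Q$, given the others, has the form $p\,d\gamma$ with $p\in\cP$, so \eqref{eps} applies. Using \eqref{same} and letting $L\to\infty$, we find that $\mu(|v_0|^2)\ge2n+m$. By \eqref{low}, $|\mu(v_0)|^2\ge m-4n=1$. \qed

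\subsection{Proof of Proposition \ref{p.order2}}\label{s5.3}
We have $|S|=\kappa(2\kappa+1)$, so $\ell=O(\log m)$. Fix $m$ such that $m>12\ell$. Consider the Gibbs distribution with the weight \eqref{W2} on the torus $(\Z/L\Z)^d$, where $L$ is a multiple of $2\ell$.

Let $A$ be the number of active cubes. Then $W=z^Ae^U$, where $|U|\le C_1L^d$ and $C_1$ does not depend on $z$. If all columns are filled with words starting at the same heights, then $A=L^d/\ell$. So the probability that $A\le2L^d/(3\ell)$ is at most
$$
\big(2e^{2C_1}z^{-1/(3\ell)}\big)^{L^d}.
$$
Fix $z$ so large that the expression in brackets is at most $1/4$. Then $\E A\ge L^d/(2\ell)$.

Replace $\rho$ by $\gamma$ at the occupied sites. By Lemma~\ref{l.aver} this changes neither the law of the skeleton nor the second moments of $v$. Integrating by parts for a fixed skeleton, and using \eqref{vir} for each active cube, we get
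\begin{equation}\label{vir2}
\E|v_0|^2\ge mL^{-d}\,\E A\ge\frac m{2\ell}>6 .
\end{equation}

Set $h_x=v_x$ at the occupied sites, and let the other $h_x$ be independent with the law $\gamma$. Fix a horizontal direction $i$. Each column lies in one layer $\{x_i=j\}$, so a skeleton is an arbitrary sequence of skeletons $a^j$ of the layers. The product of the factors $z\Phi$ between the layers $j$ and $j+1$ is a polynomial in $h^j+h^{j+1}$, symmetric in $a^j,a^{j+1}$. So Lemma~\ref{l.GD} applies. Replacing $f$ by $tf$ and expanding to the second order in $t$, we obtain
$$
\E\Big(\sum_xf_x\cdot\nabla_iv_x\Big)^2\le\E\Big(\sum_xf_x\cdot\nabla_ih_x\Big)^2\le4\sum_x|f_x|^2 .
$$
The first inequality holds because $v$ is the conditional expectation of $h$, given the skeleton and the values at the occupied sites.

Let $\mu\in\cG_h$ be a limit point of the discrete distributions as $L\to\infty$. It satisfies \eqref{IR0} for $i\le d-1$, and $\mu(|v_0|^2)>6$ by \eqref{vir2}. Let $\Gamma$ be its spectral measure, and let $\Sigma=\{k_1=\dots=k_{d-1}=0\}$. As in \eqref{IR},
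$$
\Gamma(\T^d\setminus\Sigma)\le2\,\frac{d-1}{d-3}\le6 .
$$
Therefore $\mu(|M^0|^2)=\Gamma(\Sigma)>0$. \qed

\appendix
\section{Proof of Proposition \ref{p.attr}}
Fix a stationary measure $\bar\mu=\lan\mu\ran_\Lambda\in\cG_h$ and set $\nu_t=\nu P_t$. For a box $B$ and $\eta\in S^B$ we write $\nu_t(\eta)$ and $\bar\mu(\eta)$ for the probabilities of the corresponding cylinder. Since the rates are positive, $\nu_t(\eta)>0$ for $t>0$. Put $f=\nu_t/\bar\mu$ on $S^B$ and
$$
H_B(t)=\sum_\eta\nu_t(\eta)\log f(\eta).
$$
As $\bar\mu(\eta)\ge p_*^{|B|}$, we have $0\le H_B\le C|B|$.

For $x\in B$ and $w\ne\eta_x$, let $c'$ and $c''$ be the conditional expectations of $c_x(v,w)$, given that $v=\eta$ in $B$, under $\nu_t$ and $\bar\mu$ respectively. Let $s=f(\eta^{x,w})/f(\eta)$. Then $\dot H_B=\sum_{x,\eta,w}\nu_t(\eta)\,c'\log s$. The stationarity relation $\bar\mu(\cL f)=0$ reads $\sum_{x,\eta,w}\nu_t(\eta)\,c''(s-1)=0$. Hence
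\begin{equation}\label{dH}
\dot H_B=\sum_{x,\eta,w}\nu_t(\eta)\big(c'\log s-c''(s-1)\big).
\end{equation}
The numbers $c',c''$ lie in a fixed interval $[c_*,c^*]\subset(0,\infty)$. So the expression in brackets is bounded above, uniformly in $s>0$.

If $x\in B\setminus\partial B$, then $c'=c''$, and this expression is at most $-c_*(\sqrt s-1)^2$. For such $x$ also $\bar\mu(\eta)/\bar\mu(\eta^{x,w})=p_x(\eta_x|\eta)/p_x(w|\eta)$. So the contribution of $x$ to \eqref{dH} is at most $-c_*\cE_x^B(\nu_t)$, where
$$
\cE_x^B(\nu)=\sum_{\eta\in S^B}\sum_{w\ne\eta_x}\bigg(\sqrt{\frac{p_x(\eta_x|\eta)}{p_x(w|\eta)}\,\nu(\eta^{x,w})}-\sqrt{\nu(\eta)}\bigg)^2 .
$$
The function $(a,b)\mapsto(\sqrt a-\sqrt b)^2$ is subadditive, so $\cE_x^B$ increases with $B$. Fix a box $\Delta\supset\{-1,0,1\}^d$. By homogeneity, $\cE_x^B(\nu_t)\ge\cE_0^\Delta(\nu_t)$ whenever $x+\Delta\subset B$. We integrate \eqref{dH} over $[1,T]$, divide by $|B|$, and let first $B\uparrow\Z^d$ along cubic boxes and then $T\to\infty$. This gives
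$$
\int_1^\infty\cE_0^\Delta(\nu_t)\,dt<\infty .
$$
Cylinder probabilities are Lipschitz in $t$. So the integrand is uniformly continuous, and therefore tends to zero. Thus every limit point $\nu_\infty$ is homogeneous and satisfies $\cE_0^\Delta(\nu_\infty)=0$ for all $\Delta$. This means that its one-site conditional laws are $p_x$, and $\nu_\infty\in\cG_h$ by (G1). \qed

\end{document}
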